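\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\unit}{\mathbf{1}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A Mackey--Gleason theorem for symplectic manifolds]{The Mackey--Gleason problem for quasi-states on a symplectic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

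\begin{abstract}
Let $M$ be a connected symplectic manifold. A symplectic quasi-state is a normalised monotone functional on $C_c^\infty(M)+\R\unit$ which is linear on Poisson commutative subspaces. We prove that if $\dim M\geq 4$, every symplectic quasi-state is a convex combination of a linear one and one which is invariant under all Hamiltonian diffeomorphisms. In particular, every symplectic quasi-state on $\R^{2n}$, $n\geq2$, is linear. Both results have versions for signed Lipschitz functionals, and both fail in dimension two.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{quasi-state} on an algebra of observables is a normalised monotone functional which is required to be linear only on commuting families. The Mackey--Gleason problem, in its functional form, asks whether it must be linear. Gleason \cite{Gleason} showed that this is so for the Hermitian matrices of order at least three. The work of Christensen \cite{Christensen} and Yeadon \cite{Yeadon} covers all von Neumann algebras without type $I_2$ part, and Bunce and Wright \cite{BW} replaced positivity by boundedness. The corresponding theorem for JBW$^*$-algebras is due to Escolano, Peralta and Villena \cite{EPV}.\smallskip

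The same problem makes sense in classical mechanics, where the observables are functions and the commutator is the Poisson bracket. For a connected symplectic manifold $(M,\omega)$ without boundary, we equip the real Poisson algebra $\cA=C_c^\infty(M)+\R\unit$ with the uniform norm.

\begin{definition}\label{def qs}
A \emph{Lie quasi-state} on $M$ is a mapping $\zeta:\cA\to\R$ such that
\begin{enumerate}[$(a)$]
\item $\zeta(aF+bG)=a\zeta(F)+b\zeta(G)$ whenever $a,b\in\R$ and $\{F,G\}=0$.
\end{enumerate}
It is a \emph{symplectic quasi-state} if, in addition,
\begin{enumerate}[$(a)$]\setcounter{enumi}{1}
\item $\zeta(\unit)=1$, and $\zeta(F)\leq\zeta(G)$ whenever $F\leq G$.
\end{enumerate}
\end{definition}

Every symplectic quasi-state is $1$-Lipschitz. The notion is due to Entov and Polterovich \cite{EP06}; see \cite{Lanzat} for open manifolds, and \cite{Entov,PR} for surveys. As in \cite{DZ}, we do not include any invariance or vanishing property in the definition.\smallskip

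Two kinds of non-linear examples appear in these references. On a closed surface, all the topological quasi-states of Aarnes \cite{Aarnes} are symplectic \cite[Theorem 8.1]{EP06}. These ``soft'' examples can be built from arbitrary data, such as a triple of points. In higher dimensions, Floer theory provides non-linear examples on $\CC P^n$ and on many other manifolds, and these are invariant under the Hamiltonian group. Entov and Polterovich pointed out in \cite{EP08} that, beyond this construction, the existence of a non-linear symplectic quasi-state on a given manifold of dimension greater than two was an open question. To our knowledge, there was no manifold, not even $\R^4$, on which all symplectic quasi-states were known to be linear.\smallskip

The closest earlier results exclude particular constructions. Polterovich proved that the two marginals of a symplectic quasi-state on $S^2\times S^2$ cannot both be three-point Aarnes quasi-states (see \cite[\S1.3]{DZ}). Dickstein and Zapolsky \cite{DZ} proved that the simple quasi-state which Aarnes associates with a probability measure, on a closed manifold with $\dim M\geq4$ and $H^1(M;\Z)=0$, is symplectic only if it is a Dirac measure. They asked whether other soft constructions can give non-linear symplectic quasi-states in these dimensions. There is also a finite-dimensional precedent: every continuous Lie quasi-state on $\mathfrak{sp}(2n,\R)$, $n\geq3$, is a linear functional plus a multiple of the invariant Maslov quasi-state \cite{EP09}.\smallskip

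Our aim is a theorem about \emph{all} quasi-states. We show that, when $\dim M\geq4$, the defect
$$\zeta(F+G)-\zeta(F)-\zeta(G)$$
of any Lipschitz Lie quasi-state is invariant under the Hamiltonian group (Theorem~\ref{t defect}). It follows that $\zeta$ is a linear functional plus an invariant Lie quasi-state, and that both summands can be taken monotone if $\zeta$ is monotone (Theorem~\ref{t main}). This solves the Mackey--Gleason problem affirmatively for $\R^{2n}$, $n\geq2$, and for every manifold of dimension at least four whose compact subsets are displaceable (Theorem~\ref{t Gleason}). On other manifolds it reduces the problem to invariant quasi-states, which we do not classify. In particular, our results do not contain the theorem of \cite{DZ} for the Liouville measure, whose Aarnes quasi-state is invariant.\smallskip

The plan is borrowed from the operator algebraic proof, as it is carried out in \cite{EPV}. There, linearity is first obtained on small model subalgebras, by placing them inside algebras of higher rank. A non-commuting pair is then replaced by a commuting dilation, at the cost of a small error. The latter idea goes back to Christensen \cite{Christensen}, and its Jordan form is \cite[Proposition 4.1]{EPV}. For us, a second degree of freedom supplies the extra room in both steps. A new step is needed between them, since the dynamics of a general Hamiltonian does not resemble that of any model.\smallskip

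Section~\ref{sec: quasi} sets up a language for measuring non-invariance. Section~\ref{sec: round} treats the models, which are harmonic oscillators. In Section~\ref{sec: local} we insert thin oscillators along the orbits of an arbitrary function $F$, and deduce that $\zeta(F\circ\phi)-\zeta(F)$ depends only on the values of $F$ near the support of a Hamiltonian generating $\phi$. The dilation is constructed in Section~\ref{sec: dilation}. Section~\ref{sec: main} contains the main theorems, and closes with the exceptional case of surfaces. No Floer theory is used.

\subsection{Basic notions from symplectic geometry}\ \smallskip

Unless otherwise stated, $\dim M=2n\geq4$. The flow of $K$ is denoted by $\phi_K^t$. Our signs are fixed by $\frac{d}{dt}F\circ\phi_K^t=\{F,K\}\circ\phi_K^t$ and $\{q,p\}=1$. For an open set $O$, the group $\Ham(O)$ consists of the time-one maps of Hamiltonians with compact support in $[0,1]\times O$. A compact set $Z$ is \emph{displaceable} if $\phi(Z)\cap Z=\emptyset$ for some $\phi\in\Ham(M)$. We use the following standard facts, which hold in dimension two as well (cf. \cite{MS}).
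\begin{itemize}
\item[(H1)] The isotopy $(\phi_K^t)^{-1}\phi_{K'}^t$ is generated by $(K'-K)\circ\phi_K^t$.
\item[(H2)] Each element of $\Ham(O)$ is a uniform limit of products of autonomous Hamiltonian diffeomorphisms, whose Hamiltonians are supported in a fixed compact subset of $O$.
\item[(H3)] If $dF(m)\neq0$, there are Darboux coordinates $(t,h,z)\in\R\times\R\times\R^{2n-2}$ near $m$ with $h=F$, $\{t,h\}=1$, $t(m)=0$ and $z(m)=0$.
\item[(H4)] If $O$ is connected, each germ of a symplectomorphism between two points of $O$ is the germ of an element of $\Ham(O)$.
\end{itemize}

\begin{remark}\label{r Sard}
If $E\subset\R$ is a compact null set, the identity of $\R$ is a uniform limit of smooth functions $f$ with $0\leq f'\leq1$ and $f'=0$ near $E$. By Sard's theorem, this applies to the set of critical values of any $F\in\cA$.
\end{remark}

\section{Quasi-linear maps and the Hamiltonian group}\label{sec: quasi}

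It is convenient to work with all quasi-states at once. Let $\cQ$ be the set of $1$-Lipschitz Lie quasi-states on $M$. For $F\in\cA$ define $[F]\in\ell_\infty(\cQ)$ by $[F](\zeta)=\zeta(F)$, and let $X$ be the linear span of these elements. The mapping $F\mapsto[F]$ is $1$-Lipschitz, and it is linear on commutative subspaces. Each $\phi\in\Ham(M)$ permutes $\cQ$, and so induces a linear isometry $\phi^*$ of $X$ with $\phi^*[F]=[F\circ\phi]$. For $\xi\in X$ and $K\in C_c^\infty(M)$ we put
$$|\phi|_\xi=\|\phi^*\xi-\xi\|,\qquad N_\xi(K)=\sup_{t>0}\frac{|\phi_K^t|_\xi}{t}.$$
Clearly
\begin{equation}\label{eq norm}
|\phi\psi|_\xi\leq|\phi|_\xi+|\psi|_\xi,\qquad |\phi^{-1}|_\xi=|\phi|_\xi,\qquad |\phi|_\xi\leq|\phi|_{\xi'}+2\|\xi-\xi'\|.
\end{equation}

\begin{definition}
An element $\xi\in X$ is \emph{inert} on an open set $O$ if $\phi^*\xi=\xi$ for all $\phi\in\Ham(O)$. We write $\xi\equiv_m\xi'$ if $\xi-\xi'$ is inert on a neighbourhood of $m$.
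\end{definition}

The elements which are inert on $O$ form a closed subspace of $X$. It contains $[F]$ whenever $F$ is locally constant on $O$. Hence
\begin{equation}\label{eq comm}
\{F,G\}=0\ \hbox{ on }M\ \hbox{ and }\ F-G\ \hbox{ constant near }m\quad\Longrightarrow\quad[F]\equiv_m[G].
\end{equation}
If $\xi$ is inert on $O$ and $\psi\in\Ham(M)$, then $\psi^*\xi$ is inert on $\psi^{-1}(O)$.

\begin{lemma}\label{l seminorm}
For each $\xi\in X$, the function $N_\xi$ is a seminorm, and $N_\xi(K)=\lim_{t\downarrow0}|\phi_K^t|_\xi/t$. The following statements are equivalent:
\begin{enumerate}[$(a)$]
\item $\xi$ is inert on $O$;
\item $N_\xi$ vanishes on $C_c^\infty(O)$;
\item $\xi\equiv_m0$ for every $m\in O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi=\sum a_i[F_i]$. Then $|\phi_K^t|_\xi\leq Ct$, where $C=\sum|a_i|\,\|\{F_i,K\}\|$. Therefore $|\phi_K^t|_\xi\leq(t/\varepsilon)|\phi_K^\varepsilon|_\xi+C\varepsilon$, and the supremum equals the limit. Homogeneity is clear. Subadditivity follows from \eqref{eq norm} and from $\|F_i\circ\phi_{K+K'}^t-F_i\circ\phi_K^t\circ\phi_{K'}^t\|=O(t^2)$. Finally, $(b)$ implies $(a)$ by (H2), $(a)$ implies $(c)$ trivially, and $(c)$ implies $(b)$ by a partition of unity.
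\end{proof}

The next lemma is a quantitative form of Banyaga's fragmentation \cite{Banyaga}; compare \cite{EPZ}. A set is \emph{$D$-separated} if its distinct points are at distance at least $D$.

\begin{lemma}\label{l frag}
Let $\pi:\R^{2n}\to\R^d$ be a coordinate projection and let $D\geq1$. There are $\nu\in\mathbb N$ and $c>0$, depending only on $n$ and $D$, with the following property. Let $\Omega\subseteq\R^{2n}$ be open and $0\neq K\in C_c^\infty(\Omega)$. For every sufficiently small $r>0$, and $\varepsilon=cr^2/\|K\|$, the map $\phi_K^\varepsilon$ is a product of $\nu$ factors, each of which belongs to
$$\Ham\big(\{y\in\Omega:\dist(\pi(y),\Lambda)<r\}\big)$$
for some $Dr$-separated set $\Lambda\subset\R^d$.
\end{lemma}

\begin{proof}
Fix a smooth periodic partition of unity $\chi_1,\ldots,\chi_\nu$ on $\R^d$, where $\chi_i$ is supported within distance $1/2$ of a $D$-separated set $\Lambda_i$. Put $A=\sum\|\nabla\chi_i\|$, $c=1/(8A)$, and $K_i=K\sum_{j\leq i}\chi_j(\pi/r)$. For small $r$ we have $\|\nabla K_i\|\leq2A\|K\|/r$. Thus, up to time $\varepsilon$, the flow of $K_i$ moves points by at most $r/4$. It also preserves $\supp K$. By (H1), the factors $(\phi_{K_{i-1}}^\varepsilon)^{-1}\phi_{K_i}^\varepsilon$ have the required form, with $\Lambda=r\Lambda_i$.
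\end{proof}

Inert relations are stable under the functional calculus, in the following sense.

\begin{lemma}\label{l profile}
Suppose that $G_1,\ldots,G_p\in\cA$ coincide on an open set $O$, and that $\sum a_i[G_i]$ is inert on $O$. Then $\xi=\sum a_i[f(G_i)]$ is inert on $O$ for every $f\in C^\infty(\R)$.
\end{lemma}

\begin{proof}
We may assume that $f$ has compact support. Let $G$ be the common restriction of the $G_i$ to $O$. For $w>0$ and $\theta\in\R$ consider the intervals $J_l=(\theta+4lw,\theta+4lw+3w)$, $l\in\Z$, and take $\phi\in\Ham(G^{-1}(\bigcup_lJ_l))$. It is a finite product of maps $\phi_l\in\Ham(G^{-1}(J_l))$.

By gluing Taylor polynomials we find a compactly supported smooth $\tilde f$ which is affine on each $J_l$, with slope $b_l$ say, and satisfies $\|f-\tilde f\|=O(w^2)$. Write $\tilde f$ as a finite sum $f_*+\sum_lf_l$ of smooth functions, where $f_*$ vanishes on all the intervals, and $f_l$ vanishes on all of them except $J_l$. Since $f_l(G_i)-b_lG_i$ is constant on $G^{-1}(J_l)$, and functions of $G_i$ commute, we get
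$$(\phi^*-1)[\tilde f(G_i)]=\sum_l(\phi_l^*-1)[f_l(G_i)]=\sum_lb_l(\phi_l^*-1)[G_i].$$
By hypothesis, then, $\phi^*$ fixes $\sum a_i[\tilde f(G_i)]$. Hence $|\phi|_\xi=O(w^2)$, uniformly in $\phi$ and $\theta$.

Now let $K\in C_c^\infty(O)$. Choose a smooth $4$-periodic $\beta:\R\to[0,1]$, supported in $[\frac14,\frac{11}4]+4\Z$, such that $1-\beta$ is supported in $[\frac94,\frac{19}4]+4\Z$. Set $K'=\beta(G/w)K$ and $\varepsilon=w/(8+8\|\{G,K\}\|)$. As $|\{G,K'\}|\leq|\{G,K\}|$, the function $G$ changes by at most $w/8$ along the flow of $K'$ up to time $\varepsilon$. So $\phi_{K'}^\varepsilon$ and $(\phi_{K'}^\varepsilon)^{-1}\phi_K^\varepsilon$ are of the type just considered, with $\theta=0$ and $\theta=2w$ respectively. Thus $|\phi_K^\varepsilon|_\xi=O(\varepsilon^2)$, and $N_\xi(K)=0$.
\end{proof}

\section{Harmonic oscillators}\label{sec: round}

Let $B(R)$ be the open ball of radius $R$ about the origin of $\CC^n$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,4]$ and $\chi=0$ on $[5,\infty)$, and put $g(s)=s\chi(s)$.

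\begin{definition}
A function $G\in\cA$ is \emph{round} if there are $\varrho>0$ and a symplectic embedding $\Psi:B(10\varrho)\to M$ such that $G(\Psi(w))=\varrho^2g(|w|^2/\varrho^2)$, and $G=0$ off the image of $\Psi$. We call $\Psi$ its \emph{chart}, $\varrho$ its \emph{radius}, and $\Psi(B(\varrho)\setminus\{0\})$ its \emph{core}. A \emph{model} is a function $\lambda G+c$, where $G$ is round, $\lambda>0$ and $c\in\R$. It has the same chart and core as $G$.
\end{definition}

On the core $G=|w|^2$, and its flow is a free circle action. By (H3) and (H4), any function with $dF(m)\neq0$ coincides near $m$ with a model whose core contains $m$. Multiplying $\omega$ by a positive constant changes neither $\cQ$, nor the groups $\Ham(O)$, nor the class of models. We use this freedom to normalise a radius to $1$.\smallskip

Our first lemma plays the role of Gleason's theorem for matrices.

\begin{lemma}\label{l polynomial}
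Identify $B(10)$ with a subset of $M$ by a symplectic embedding.
\begin{enumerate}[$(a)$]
\item Let $w=w'+w''$ be the decomposition given by an orthogonal splitting of $\CC^n$ into two non-zero complex subspaces, and put $\theta(w)=\chi(|w'|^2/4)\chi(|w''|^2/4)$. For every $x\in B(1)$ the element
$$[g(|w-x|^2)]-[\theta\, g(|w'-x'|^2)]-[\theta\, g(|w''-x''|^2)]$$
is inert on $B(1)$.
\item Let $\zeta\in\cQ$ and $\phi\in\Ham(B(1))$, and write $G_x(w)=g(|w-x|^2)$. Then $u(x)=\zeta(G_x\circ\phi)-\zeta(G_x)$ is a polynomial function of $x\in B(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ The three functions are compactly supported in $B(7)$. The first commutes with the other two, because $\theta=1$ near its support. The other two commute with each other, because $\chi(|w'|^2/4)=1$ near the support of $g(|w'-x'|^2)$, and likewise for $w''$. On $B(1)$ the first function is the sum of the other two.

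$(b)$ The function $u$ is continuous. By $(a)$, for every splitting it has the form $u_1(x')+u_2(x'')$. So $\partial_e\partial_fu=0$, in the sense of distributions, whenever $e$ and $f$ are orthogonal for the Hermitian product. After mollifying, we may assume that $u$ is smooth. Its real Hessian $H$ at a point then satisfies $He=\lambda(e)e$, with $\lambda(e)\in\CC$, for every $e\neq0$. Additivity gives $\lambda(e)=\lambda(f)$ for $\CC$-independent $e,f$. As $n\geq2$, it follows that $\lambda$ does not depend on $e$, and it is real because $H$ is symmetric. Finally $\partial_k\lambda=\partial_j\partial_j\partial_ku=0$ for $j\neq k$. Hence $u$ is a polynomial of degree at most two.
\end{proof}

A polynomial is determined by its values on a small ball. This turns Lemma~\ref{l polynomial} into a locality statement.

\begin{lemma}\label{l same germ}
If two round functions $G,G'$ coincide near a point $m$ of both cores, then $[G]\equiv_m[G']$.
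\end{lemma}

\begin{proof}
By \eqref{eq comm} we may decrease the larger radius. So assume that both radii are $1$. Let $\Psi,\Psi'$ be the charts, and let $w_0=\Psi^{-1}(m)$.

The germ $\sigma=(\Psi')^{-1}\Psi$ at $w_0$ preserves $|w|^2$. We claim that it extends to a symplectomorphism of $\CC^n$ preserving $|w|^2$. After composing with a unitary, assume that $\sigma(w_0)=w_0$. Take Darboux coordinates $y=(t,h,z)$ centred at $w_0$, with $h=|w|^2-|w_0|^2$. The germs $\sigma(sy)/s$ join $\sigma$ to its differential. The linear symplectic maps preserving $h$ form a connected group. So $\sigma$ is joined to the identity by symplectic germs which fix $w_0$ and preserve $h$. The Hamiltonians generating this path commute with $h$, and hence depend only on $(h,z)$. Cutting them off in these variables, and extending them constantly along the circles $e^{i\theta}w$, proves the claim.

We may therefore change $\Psi'$, without changing $G'$, so that $\Psi=\Psi'$ on a ball $\{|w-w_0|<4\varepsilon\}\subset B(1)$. Let $O=\Psi(\{|w-w_0|<\varepsilon\})$, $\phi\in\Ham(O)$ and $\zeta\in\cQ$. Let $u,u'$ be the polynomials given by Lemma~\ref{l polynomial}$(b)$ for the two charts. If $|x-w_0|<\varepsilon$, the function $\varepsilon^2g(|w-x|^2/\varepsilon^2)$ commutes with $G_x$ and equals it on $O$, so it may replace $G_x$ in computing $u(x)$ and $u'(x)$. It is supported where the charts agree, whence $u(x)=u'(x)$. Thus $u=u'$, and the equality $u(0)=u'(0)$ is the desired conclusion.
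\end{proof}

It remains to compare oscillators with different energies and frequencies.

\begin{lemma}\label{l Pexider}
Suppose that $B(10)$ embeds symplectically in $M$. Let $F$ be a germ at $m$ with $F(m)=0$ and $dF(m)\neq0$. For $k>0$ and $0<a<1$, let $\gamma(k,a)$ be the class of $[G]$ modulo $\equiv_m$, where $G$ is any round function which has $m$ in its core and equals $kF+a$ near $m$. Then, for $0<c<1$, the difference $\gamma(k,a+c)-\gamma(k,a)$ does not depend on $k>0$ or on $a\in(0,1-c)$.
\end{lemma}

\begin{proof}
The classes are well defined by Lemma~\ref{l same germ}. Write $\CC^n=\CC\oplus\CC^{n-1}$. By (H3) and (H4) we can embed $B(10)$ so that $m=0$ and $F=\ell'(w')+\ell''(w'')$ near $0$, where $\ell',\ell''$ are non-zero real linear forms.

For $k'>0$ and $0<a'<1$ choose $\psi'$ in the Hamiltonian group of the unit disc such that $|\psi'(w')|^2=k'\ell'(w')+a'$ near $0$. Choose $\psi''$ in the same way for $k'',a''$, in the unit ball of $\CC^{n-1}$. The product isotopy preserves $\{|w'|\leq5,\ |w''|\leq5\}$. So some $\psi\in\Ham(B(10))$ equals $\psi'\times\psi''$ on this set. If $a'+a''<1$, the round function $g(|\psi(w)|^2)$ has $m$ in its core, and equals $k'\ell'+k''\ell''+a'+a''$ near $m$. Denote its class by $\gamma(k',k'',a'+a'')$. Applying $\psi^*$ to Lemma~\ref{l polynomial}$(a)$, with $x=0$, we obtain
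$$\gamma(k',k'',a'+a'')=\alpha(k',a')+\beta(k'',a''),$$
where $\alpha$ and $\beta$ are the classes of $[\theta\,g(|\psi'(w')|^2)]$ and $[\theta\,g(|\psi''(w'')|^2)]$. Hence, for every $0<b<a$,
$$\begin{aligned}
\gamma(k',k'',a+c)-\gamma(k',k'',a)&=\alpha(k',b+c)-\alpha(k',b)\\&=\beta(k'',b+c)-\beta(k'',b).
\end{aligned}$$
The left-hand side is thus independent of $k''$, of $k'$, and of $a$.
\end{proof}

\begin{proposition}\label{p models}
If two models $P,P'$ coincide near a point $m$ of both cores, then $[f(P)]\equiv_m[f(P')]$ for every $f\in C^\infty(\R)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l profile}, it suffices to prove the following: if $G,G'$ are round, $m$ lies in both cores, and $H=(G'-c)/k$ equals $G$ near $m$ for some $k>0$ and $c\in\R$, then $[G]\equiv_m[H]$. Normalise the larger radius to $1$.

Take coordinates as in (H3), with $h=G$. Let $b$ be equal to $t$ near $m$, and compactly supported in an open subset of both cores on which $G=H$. Given $\lambda>0$, put
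$$\psi_s=\phi_{(G-s)b}^{-\log\lambda},\qquad E_s=s+\frac{E\circ\psi_s-s}{\lambda}\qquad(s\in\R,\ E\in\{G,H\}).$$
The flow of $(h-s)t$ at time $-\log\lambda$ multiplies $h-s$ by $\lambda$ and $t$ by $1/\lambda$. So there are an open interval $J\ni G(m)$ and a neighbourhood $O$ of $m$, contained in both cores, such that $G_s=H_s=G=H$ on $O$ for all $s\in J$. The functions $G\circ\psi_s$ and $G'\circ\psi_s$ are round, with the same cores as $G$ and $G'$.\smallskip

\emph{Claim.} Let $a_1,\ldots,a_4\in\R$. If $a_1[G]+a_2[H]+a_3[G_s]+a_4[H_s]$ is inert on $O$ for every $s\in J$, then $(a_1+a_3)[G]+(a_2+a_4)[H]\equiv_m0$.\smallskip

Take a smooth $f$ which vanishes near $-\infty$, such that $f'$ is compactly supported in $J$ and equals $1$ near $G(m)$. Let $\kappa:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For small $w$, subdivide a subinterval of $J$ containing $\supp f'$ by points $s_j$ with spacing $w$, and put
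$$f_j(s)=(f(s_{j+1})-f(s_j))\,\kappa((s-s_j)/w^2).$$
Since $\{E-s,(G-s)b\}=(E-s)\{E,b\}$, the function $E_s-s$ is the product of $E-s$ and a positive function which is bounded above and away from zero, uniformly in $s$. So, for small $w$, the function $f_j(E_{s_j})$ vanishes where $E\leq s_j-w/3$, and equals $f(s_{j+1})-f(s_j)$ where $E\geq s_j+w/3$. These functions therefore commute with each other, and their sum is within $O(w)$ of $f(E)$. The same holds for the functions $f_j(E)$. Hence both $\sum_j[f_j(E_{s_j})]$ and $\sum_j[f_j(E)]$ tend to $[f(E)]$ as $w\to0$. Apply Lemma~\ref{l profile}, with $f_j$, to the relation for $s=s_j$. Summing over $j$ and letting $w\to0$ proves the claim, because $[f(E)]\equiv_m[E]$ by \eqref{eq comm}.\smallskip

Suppose first that $k=1$, and take $\lambda=2$. By Lemma~\ref{l same germ} and symmetry we may assume that $c>0$. At each $y\in O$, Lemma~\ref{l Pexider}, for the germ $G-G(y)$, gives
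$$[G'\circ\psi_s]-[G\circ\psi_s]\equiv_y[G']-[G].$$
So $2[H_s]-2[G_s]-[H]+[G]$ is inert on $O$, and the claim yields $[G]\equiv_m[H]$.

For general $k$, take $\lambda=k$. The round functions $G\circ\psi_s$ and $G'$ now differ by a constant on $O$. By the case just proved, $[G_s]-[H]$ is inert on $O$. The claim again yields $[G]\equiv_m[H]$.
\end{proof}

\section{Locality for arbitrary Hamiltonians}\label{sec: local}

In this section we show that the class of $[F]$ modulo $\equiv_m$ depends only on the germ of $F$ at $m$. We approximate $F$ by a staircase, and modify each step so that, along a thin tube, it becomes a step of a model. For a tube of radius $r$ and length $T$ the cost is of order $r^2/T$. Since $T$ can be taken large, this beats the factor $r^{-2}$ lost in fragmentation.

\subsection{Plugs and flow boxes}\ \smallskip

We use coordinates $(t,h,z)$ on $\R^{2n}$, and write $Z=\{|t|\leq1,\ |z|\leq1\}$. The variable $h$ is unrestricted on $Z$.

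\begin{lemma}\label{l plug}
There exist an integer $L\geq2$, a number $0<\delta_0<1$, a smooth function $\kappa:\R\to[0,1]$ with $\kappa=0$ on $(-\infty,-\delta_0]$ and $\kappa=1$ on $[\delta_0,\infty)$, a model $P$ on $\R^{2n}$ whose chart takes values in $W=\{|t|,|h|,|z|<L\}$, and a smooth $S:\R^{2n}\to[0,1]$, such that:
\begin{enumerate}[$(a)$]
\item $S=\kappa(h)$ on $Z$, and also outside a compact subset of $W$.
\item If $y\in Z$ and $|h(y)|\leq\delta_0$, then $y$ lies in the core of $P$, $P=h$ near $y$, and $S=\kappa(P)$ near the whole $P$-orbit of $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a model $P$ which equals $h$ on an open neighbourhood $O$ of $0$ contained in its core. The orbit $\gamma$ of $0$ is a circle, which within $O$ meets the $h$-axis only at $0$. We can remove all its other intersections with this axis. Indeed, since $2n>2$, the curve $\gamma+v$ misses the axis for almost every vector $v$. Take such a $v$ very small, and cut off the Hamiltonian of the translation by $v$ with a fixed function which vanishes near $0$ and equals $1$ near the other intersections. Transport $P$ by the resulting time-one map, and shrink $O$.

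For small $\varepsilon$, the union $\widehat D$ of the orbits through $D=\varepsilon Z\cap\{h=0\}\subset O$ meets $\varepsilon Z$ only in $D$. Inside $O$ this holds because $P=0$ on $\widehat D$. Outside $O$ it holds because $\gamma\setminus O$ is at positive distance from the $h$-axis. Replacing $P(y)$ by the model $P(\varepsilon y)/\varepsilon$, we may assume that $\varepsilon=1$.

Choose a compactly supported smooth $\beta:\R^{2n}\to[0,1]$ with $\beta=1$ near $\widehat D$ and $Z\cap\supp\beta\subset O$. Take $\delta_0$ so small that $Z\cap\{|h|\leq\delta_0\}$ lies in $O$, and that the orbits through this set lie in the interior of $\{\beta=1\}$. Choose $\kappa$ as in the statement, put $S=\beta\kappa(P)+(1-\beta)\kappa(h)$, and take $L$ large.
\end{proof}

These objects depend only on $n$, and are fixed from now on. Up to Proposition~\ref{p generic} we also fix the following data:
\begin{itemize}
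\item a function $F\in\cA$, and a Darboux chart $U=(-t_0,t_0)\times\Sigma$ in which $F=h$, where $t_0\leq1$ and $\Sigma\subset\R\times\R^{2n-2}$ is open;
\item a model $P_0$ on $M$ whose core contains $U$, with $P_0=F$ on $U$;
\item a smooth function $f$ with $|f'|\leq1$, and the element $\xi=[f(F)]-[f(P_0)]$.
\end{itemize}
A \emph{$T$-box} is a symplectic embedding $\iota:(-LT,LT)\times V\to M$ with $F\circ\iota=h$, where $V\subset\R\times\R^{2n-2}$ is open. Its \emph{middle} is $\iota((-T,T)\times V)$. A box may pass through $U$ many times.

\begin{lemma}\label{l tube}
Let $\iota$ be a $T$-box, and let $V_0$ be a relatively compact open subset of $V$. For all sufficiently small $r>0$ the following holds. If $\Lambda\subset\R^{2n-2}$ is $3Lr$-separated, and
$$O_r=U\cap\iota\big(\{|t|<T,\ (h,z)\in V_0,\ \dist(z,\Lambda)<r\}\big),$$
then $|\phi|_\xi\leq20Lr^2/T$ for every $\phi\in\Ham(O_r)$.
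\end{lemma}

\begin{proof}
Put $\delta=r^2/T$ and $s_j=3L\delta j$. For $j\in\Z$ and $z_0\in\Lambda$, the map
$$A_{j,z_0}(t,h,z)=(Tt,\ s_j+\delta h,\ z_0+rz)$$
multiplies the symplectic form by $r^2$. The sets $A_{j,z_0}(W)$ are disjoint. Call $(j,z_0)$ \emph{relevant} if $A_{j,z_0}(W)$ meets $\R\times V_0$. There are finitely many relevant pairs, and for small $r$ the corresponding sets lie in the domain of $\iota$.

Define $S_j$ to be $S\circ(\iota A_{j,z_0})^{-1}$ on $\iota A_{j,z_0}(W)$, for each relevant $(j,z_0)$, and $\kappa((F-s_j)/\delta)$ elsewhere. By Lemma~\ref{l plug}$(a)$, $S_j\in\cA$. It vanishes where $F\leq s_j-L\delta$, and equals $1$ where $F\geq s_j+L\delta$. Let $a_j=f(s_{j+1})-f(s_j)$, choose $p$ with $s_p>\|F\|+\|P_0\|$, and set
$$F'=f(s_{-p})+\sum_{|j|\leq p}a_jS_j,\qquad P'=f(s_{-p})+\sum_{|j|\leq p}a_j\,\kappa\Big(\frac{P_0-s_j}\delta\Big).$$
Then $\|F'-f(F)\|$ and $\|P'-f(P_0)\|$ are at most $5L\delta$. By \eqref{eq norm}, it is enough to prove that $[F']\equiv_y[P']$ for every $y\in O_r$.

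Let $z_0$ be the point of $\Lambda$ with $|z(y)-z_0|<r$. By Lemma~\ref{l plug}$(a)$, every $S_j$ equals $\kappa((F-s_j)/\delta)$ near $y$. If $|F(y)-s_j|>\delta_0\delta$ for all $j$, both $F'$ and $P'$ are constant near $y$, and we are done.

Otherwise $|F(y)-s_j|\leq\delta_0\delta$ for one $j$, and $(j,z_0)$ is relevant. Transport $P$ by $\iota A_{j,z_0}$, and extend it by a constant. This gives a model $\tilde P$ on $M$ which has $y$ in its core, and coincides near $y$ with the model $(P_0-s_j)/\delta$. By Lemma~\ref{l plug}$(b)$, the function $F'-a_j\kappa(\tilde P)$ is constant on a neighbourhood of the $\tilde P$-orbit of $y$. Take a smooth $\rho$ which is supported in this neighbourhood, equals $1$ near the orbit, and is invariant under the circle action of $\tilde P$. Then $\rho F'$ commutes on all of $M$ with both $F'$ and $\kappa(\tilde P)$. By \eqref{eq comm} and Proposition~\ref{p models},
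$$[F']\equiv_y[\rho F']\equiv_ya_j[\kappa(\tilde P)]\equiv_ya_j\Big[\kappa\Big(\frac{P_0-s_j}\delta\Big)\Big]\equiv_y[P'].$$
\end{proof}

Combining Lemma~\ref{l tube} with Lemma~\ref{l frag}, for $\pi=z$ and $D=3L$, and letting $r\to0$, we obtain the next estimate with $C_1=20L\nu/c$.

\begin{corollary}\label{c box}
There is a constant $C_1$, depending only on $n$, such that $N_\xi(K)\leq C_1\|K\|/T$ whenever $K\in C_c^\infty(U)$ is supported in the middle of a $T$-box.\hfill$\Box$
\end{corollary}

For $T\geq1$ let
$$\Pi_T=\{y\in U:\phi_F^\tau(y)=y\ \hbox{ for some }0<\tau\leq2LT\}.$$
This set is closed in $U$, since $dF\neq0$ there. Away from it we can use Rokhlin towers.

\begin{lemma}\label{l aperiodic}
Put $C_2=(4L+3)C_1$. If $T\geq1$ and $K\in C_c^\infty(U\setminus\Pi_T)$, then $N_\xi(K)\leq C_2\|K\|/T$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem there is a linear functional $\sigma$ on $C_c^\infty(U)$ which is dominated by $N_\xi$ and satisfies $\sigma(K)=N_\xi(K)$. Every point of $U$ lies in the middle of some short box. So Corollary~\ref{c box} shows that $\sigma$ is a signed Radon measure on $U$. It also shows that $|\sigma|(U\cap O)\leq C_1/T$ whenever $O$ is the middle of a $T$-box. We have to prove that $|\sigma|(Y)\leq C_2/T$, where $Y=\supp K$.

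Identify $\Sigma$ with $\{t=0\}$, and let $Y_0$ be the projection of $Y$ to $\Sigma$. Say that $x,x'\in\Sigma$ are \emph{related} if $\phi_F^\tau(x)=x'$ for some $0<|\tau|\leq2LT$; necessarily $|\tau|\geq t_0$. No point of $Y_0$ is related to itself. By compactness, $Y_0$ is covered by finitely many open sets $\Sigma_i\subset\Sigma$, none of which contains a related pair. Inductively, let $\Gamma_i$ be the set of points of $Y_0\cap\Sigma_i$ not related to any point of $\bigcup_{l<i}\Gamma_l$. The set $\Gamma=\bigcup_i\Gamma_i$ contains no related pair, and each point of $Y_0$ either belongs to $\Gamma$ or is related to a point of it.

For $j\in\Z$, the map $\iota_j(t,x)=\phi_F^{jT+t}(x)$ is a symplectic local diffeomorphism $\R\times\Sigma\to M$ with $F\circ\iota_j=h$. It takes Borel sets to Borel sets; in particular, $\Gamma$ is Borel. By construction, $\iota_j$ is injective on $[-LT,LT]\times\Gamma$, and
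$$Y\subset\bigcup_{|j|\leq2L+1}\iota_j((-T,T)\times\Gamma).$$
If $\Gamma'\subset\Gamma$ is compact, $\iota_j$ is injective on $[-LT,LT]\times V$ for some neighbourhood $V$ of $\Gamma'$, and so gives a $T$-box. Hence the finite Borel measure $\Gamma'\mapsto|\sigma|(Y\cap\iota_j((-T,T)\times\Gamma'))$ on $\Gamma$ is at most $C_1/T$ on compact sets. By inner regularity its total mass is at most $C_1/T$. It remains to sum over $j$.
\end{proof}

\subsection{Closed orbits}\ \smallskip

Return maps of closed orbits will be taken on a transversal inside the energy level. A non-constant closed orbit is \emph{degenerate} if its linearised first return map has a root of unity as an eigenvalue. Let $\Delta_T$ be the set of points of $\Pi_T$ which have a period $\tau\leq2LT$, not necessarily the least one, whose linearised return map has the eigenvalue $1$. This set is closed in $U$, and its points lie on degenerate orbits.

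\begin{lemma}\label{l cylinders}
The estimate of Lemma~\ref{l aperiodic} holds for all $K\in C_c^\infty(U\setminus\Delta_T)$.
\end{lemma}

\begin{proof}
Let $y\in\Pi_T\cap\supp K$. A point of $\Pi_T$ close to $y$ has a period close to one of the finitely many periods $\tau\leq2LT$ of $y$. By the implicit function theorem, each of the corresponding iterates of the first return map has exactly one fixed point near $y$ on each nearby level. It must be the fixed point of the first return map itself. So, near $y$, the set $\Pi_T$ lies in a smooth surface $\{z=z(h)\}$. The time-one map of a Hamiltonian depending only on $(h,z)$, and linear in $z$, preserves $h$ and takes this surface to $\{z=0\}$. Thus $y$ lies in the middle of a short box in whose coordinates $\Pi_T\subset\{z=0\}$.

Choose finitely many smooth functions $0\leq\beta_i\leq1$, each compactly supported in the middle of such a box, so that the interiors of the sets $\{\beta_i=1\}$ cover $\Pi_T\cap\supp K$. In the coordinates of the first box put
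$$K_\varepsilon=K\big(1-\beta_1\chi(|z|^2/\varepsilon^2)\big).$$
By (H1), the map $(\phi_K^\varepsilon)^{-1}\phi_{K_\varepsilon}^\varepsilon$ is generated by a Hamiltonian supported in $\supp K$, within distance $O(\varepsilon)$ of $\supp\beta_1\cap\{|z|\leq3\varepsilon\}$. Lemma~\ref{l tube}, with $\Lambda=\{0\}$ and $r$ a fixed multiple of $\varepsilon$, gives
$$|\phi_K^\varepsilon|_\xi\leq\varepsilon N_\xi(K_\varepsilon)+O(\varepsilon^2).$$
Hence $N_\xi(K)\leq N_\xi(K_\varepsilon)+o(1)$ as $\varepsilon\to0$. Moreover $|K_\varepsilon|\leq|K|$, and $\supp K_\varepsilon$ misses the part of $\Pi_T$ in the interior of $\{\beta_1=1\}$. Repeating this with $\beta_2,\beta_3,\ldots$ we arrive, with arbitrarily small total error, at a function to which Lemma~\ref{l aperiodic} applies.
\end{proof}

\begin{proposition}\label{p generic}
If only countably many degenerate orbits of $F$ meet $U$, then $[F]-[P_0]$ is inert on $U$.
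\end{proposition}

\begin{proof}
Fix $K\in C_c^\infty(U)$ and $T\geq1$. The set $E=F(\Delta_T\cap\supp K)$ is compact and countable. Take $f$ as in Remark~\ref{r Sard}, and a smooth $\beta:\R\to[0,1]$ with $\beta=0$ near $E$ and $\beta=1$ near $\supp f'$. Both $f(F)$ and $f(P_0)$ are locally constant near the support of $(1-\beta(F))K$. Lemma~\ref{l cylinders} therefore gives
$$|\phi_K^t|_\xi\leq tN_\xi(K)=tN_\xi(\beta(F)K)\leq tC_2\|K\|/T\qquad(t>0).$$
As $f$ tends to the identity, $\xi$ tends to $[F]-[P_0]$, and the bound on $|\phi_K^t|$ passes to the limit. Now let $T\to\infty$.
\end{proof}

The hypothesis just used is generic, by work of Robinson \cite{Robinson}. We include the argument in the form we need.

\begin{lemma}\label{l Robinson}
Let $F,F'\in\cA$, and let $O$ be a relatively compact open set. There are functions $H\in C_c^\infty(M)$ of arbitrarily small norm such that only countably many degenerate orbits of $F+H$ and of $F'+H$ meet $O$.
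\end{lemma}

\begin{proof}
Take a sequence $(H_i)$ with dense span in $C_c^\infty(O)$ and with $\|H_i\|_{C^i}\leq1$. For $\lambda\in\ell_1$ put $F_\lambda=F+\sum\lambda_iH_i$. By Baire's theorem, it suffices to show that $F_\lambda$ has the required property for all $\lambda$ outside a meagre set.

Suppose that $y\in O$ lies on a non-constant closed orbit of $F_{\lambda_0}$, of least period $\tau$. Take coordinates (H3) for $F_{\lambda_0}$ at $y$. On the transversal $\{t=0\}$ use the coordinates $h=F_\lambda$ and $z$, where $z$ is a Darboux coordinate on each level, depending smoothly on the restriction of the Hamiltonian to the transversal. The return map at times close to $\tau$ has the form $(h,z)\mapsto(h,R(\lambda,h,z))$.

Consider a perturbation $b(t)k(z)$, where $b$ has integral $1$ and is supported in a short interval not containing $0$. Cut it off in $(h,z)$ so that the orbit crosses its support only once. Near the orbit, small multiples of this perturbation compose $R$ with the flow of $k$. Letting $k$ range over the polynomials of degree at most two, and using density, we see that
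$$(\lambda,h,z)\longmapsto(R-z,\ D_zR)\in\R^{2n-2}\times Sp(2n-2,\R)$$
is a submersion near the given point. The symplectic matrices having a root of unity as an eigenvalue form a countable union of proper algebraic subsets, hence of submanifolds of positive codimension. Since $(h,z)$ ranges over a space of dimension $2n-1$, the Sard--Smale theorem \cite{Smale} shows that, for $\lambda$ outside a meagre set, this neighbourhood contains only countably many degenerate fixed points. The space of triples $(\lambda_0,y,\tau)$ is separable and metrisable, so countably many such neighbourhoods account for all the orbits.
\end{proof}

\begin{theorem}\label{t locality}
If $F,F'\in\cA$ coincide on an open set $O$, then $[F]-[F']$ is inert on $O$.
\end{theorem}

\begin{proof}
We may assume that $O$ is relatively compact. Inertness passes to limits, so by Lemma~\ref{l Robinson} we may also assume that only countably many degenerate orbits of $F$ and of $F'$ meet $O$. Near a point of $O$ at which $dF\neq0$, Proposition~\ref{p generic} applies to $F$ and to $F'$, with the same $U$ and $P_0$. So $[F]-[F']$ is inert on $O\cap\{dF\neq0\}$. By Lemma~\ref{l profile}, the same holds for $[f(F)]-[f(F')]$. If $f'=0$ near the critical values of $F$, the latter element is inert near the remaining points of $O$ as well. Remark~\ref{r Sard} completes the proof.
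\end{proof}

\section{Commuting dilations and quadratic polynomials}\label{sec: dilation}

Thanks to Theorem~\ref{t locality}, we can now use functions which commute only locally.

\begin{lemma}\label{l local comm}
If $F,G\in\cA$ commute on an open set $O$, then $[F+G]-[F]-[G]$ is inert on $O$.
\end{lemma}

\begin{proof}
By Remark~\ref{r Sard} we may replace $F$ by $f(F)$, with $f'=0$ near the critical values of $F$. Near a critical point of $F$ the function $f(F)$ is constant, and the assertion follows from Theorem~\ref{t locality}. Near any other point $m\in O$, take coordinates (H3) with $h=F-F(m)$. There $f(F)=a(h)$ and $G=b(h,z)$.

Choose $\tilde h(t,h)$ with small support and small norm, equal to $h$ near the origin. Choose cut-off functions $\chi_0(t,h)$, $\chi_1(z)$, $\chi_2(z)$ with small supports, such that $\chi_0=1$ near $\supp\tilde h$, $\chi_1=1$ near $0$, and $\chi_2=1$ near $\supp\chi_1$. Then $a(\tilde h\chi_2)$ and $b(\tilde h,z)\chi_0\chi_1$ belong to $\cA$, commute on $M$, and agree near $m$ with $f(F)$ and $G$. Theorem~\ref{t locality} gives $[f(F)+G]\equiv_m[f(F)]+[G]$.
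\end{proof}

For the rest of this section, let $O\subset M$ be a Darboux chart, identified with a bounded open subset of $\R^{2n}$. Fix $\zeta\in\cQ$ and $\phi\in\Ham(O)$. Choose $\beta\in C_c^\infty(O)$, with $0\leq\beta\leq1$, which equals $1$ on an open set $O'$ such that $\phi\in\Ham(O')$. Define
$$\eta(F)=\zeta((\beta F)\circ\phi)-\zeta(\beta F)\qquad(F\in C^\infty(\R^{2n})).$$
By Lemma~\ref{l local comm}, $\eta$ is linear on commutative subspaces. Moreover,
\begin{equation}\label{eq eta}
|\eta(F)-\eta(G)|\leq2\sup_O|F-G|.
\end{equation}

The next result is our version of Christensen's dilation. An auxiliary degree of freedom $(q,p)$ replaces the auxiliary projections of \cite[Proposition 4.1]{EPV}.

\begin{proposition}\label{p dilation}
Let $(q,p,z)$ be linear symplectic coordinates on $\R^2\times\R^{2n-2}$. Then $\eta$ is linear on the smooth functions of $z$.
\end{proposition}

\begin{proof}
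Let $F,G$ be functions of $z$. By \eqref{eq eta} we may assume that they have compact support in $\R^{2n-2}$. After adding a constant to $G$, we may also assume that $H=F+G\geq1$. Put $Y=F/H$ and, for $\varepsilon>0$,
$$H_\varepsilon(p,z)=H(\phi_Y^{\varepsilon p}(z)).$$
Then $\{H_\varepsilon,q\}=-\partial_pH_\varepsilon=-\varepsilon\{H_\varepsilon,Y\}$. So $H_\varepsilon$ commutes with $q+\varepsilon Y$. Also $H_\varepsilon=H+O(\varepsilon)$ on the bounded set $O$.

Let $(\rho_j(q))_{j\in\Z}$ be a smooth partition of unity with $\supp\rho_j\subset\{|q-j\varepsilon^2|<\varepsilon^2\}$. The functions
$$u_j=\rho_j(q)H_\varepsilon,\qquad v_j=Y+\frac{q-j\varepsilon^2}{\varepsilon}$$
commute, and $|v_j-Y|\leq\varepsilon$ on the support of $u_j$. For $e\in\{0,1\}$ put
$$\theta_e=\sum_{j\equiv e\ (2)}\rho_j,\qquad F_e=\sum_{j\equiv e\ (2)}u_jv_j,\qquad G_e=\sum_{j\equiv e\ (2)}u_j(1-v_j).$$
Indices of equal parity have disjoint supports. Hence $\{F_e,G_e\}=0$, while on $O$ we have $F_e=\theta_eF+O(\varepsilon)$ and $G_e=\theta_eG+O(\varepsilon)$. By \eqref{eq eta},
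$$\eta(\theta_e(F+G))=\eta(\theta_eF)+\eta(\theta_eG)+O(\varepsilon).$$
For every function $E$ of $z$, the functions $\theta_0E$ and $\theta_1E$ commute and have sum $E$. Adding over $e$, and letting $\varepsilon\to0$, we get $\eta(F+G)=\eta(F)+\eta(G)$.
\end{proof}

\begin{proposition}\label{p quadratic}
The functional $\eta$ is linear on the polynomials of degree at most two. Consequently, if $F,G\in\cA$ coincide on $O$ with such polynomials, then $[F+G]-[F]-[G]$ is inert on $O$.
\end{proposition}

\begin{proof}
Given affine functions $\ell_1,\ell_2$, the functional $\eta$ is linear on the smooth functions of $(\ell_1,\ell_2)$. This is clear if they commute. Otherwise it follows from Proposition~\ref{p dilation}, since $n\geq2$. So the continuous function $\ell\mapsto\eta(\ell^2)$ satisfies the parallelogram law, and is a quadratic form on the space of affine functions. Thus there is a linear functional $\lambda$ on the polynomials of degree at most two such that $\lambda(\ell^2)=\eta(\ell^2)$. It agrees with $\eta$ on every quadratic form in two affine functions.

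By continuity, it suffices to prove $\eta(P)=\lambda(P)$ when the Hamiltonian matrix of the quadratic part of $P$ has distinct non-zero eigenvalues. We use Williamson's normal form \cite[Appendix 6]{Arnold}. In suitable affine symplectic coordinates, such a $P$ is a constant plus a sum of terms in disjoint sets of variables, each of one of the forms
$$a\,q_ip_i,\qquad a(q_i^2+p_i^2),\qquad a(q_ip_i+q_jp_j)+b(q_ip_j-q_jp_i).$$
The two summands of the last form commute. Each of them is in turn a sum of two commuting quadratic forms in two linear functions, because
$$4(q_ip_j-q_jp_i)=\big((q_i+p_j)^2+(p_i-q_j)^2\big)-\big((q_i-p_j)^2+(p_i+q_j)^2\big).$$
Hence $\eta(P)=\lambda(P)$. The last assertion follows from Theorem~\ref{t locality}, as $\zeta$ and $\phi$ were arbitrary.
\end{proof}

\section{A Mackey--Gleason theorem for symplectic manifolds}\label{sec: main}

On a ball of radius $r$ a smooth function differs from a quadratic polynomial by $O(r^3)$, whereas fragmentation costs only a factor $r^{-2}$. This gives the central result.

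\begin{theorem}\label{t defect}
Let $M$ be a connected symplectic manifold of dimension at least four, and let $\zeta$ be a Lipschitz Lie quasi-state on $M$. Then, for every $\phi\in\Ham(M)$, the functional $F\mapsto\zeta(F\circ\phi)-\zeta(F)$ is linear.
\end{theorem}

\begin{proof}
We must show that $\xi=[F+G]-[F]-[G]$ is inert on $M$ for all $F,G\in\cA$. By Lemma~\ref{l seminorm}, it is enough to work in an open set $\Omega$ which is relatively compact in a Darboux chart.

Let $r$ be small, and let $\Lambda$ be a $5r$-separated set. For each $x\in\Lambda$ within distance $r$ of $\Omega$, replace $F$ and $G$ on the ball of radius $r$ about $x$ by their second Taylor polynomials at $x$, interpolating with a cut-off function supported in the ball of radius $2r$. This changes $F$ and $G$ by $O(r^3)$, uniformly in $\Lambda$. By Proposition~\ref{p quadratic} and \eqref{eq norm}, we have $|\psi|_\xi=O(r^3)$ for all $\psi\in\Ham(\{y\in\Omega:\dist(y,\Lambda)<r\})$.

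For $0\neq K\in C_c^\infty(\Omega)$, Lemma~\ref{l frag}, with $\pi$ the identity and $D=5$, now gives $|\phi_K^\varepsilon|_\xi=O(\varepsilon^{3/2})$. Therefore $N_\xi(K)=0$.
\end{proof}

Call $\zeta$ \emph{invariant} if $\zeta(F\circ\phi)=\zeta(F)$ for all $F\in\cA$ and $\phi\in\Ham(M)$. Let $\widehat M$ be $M$ if $M$ is closed, and its one-point compactification otherwise. Then $\cA$ is dense in $C(\widehat M)$, and $\cA^*$ is the space of finite signed measures on $\widehat M$.

\begin{theorem}\label{t main}
Let $M$ be a connected symplectic manifold of dimension at least four.
\begin{enumerate}[$(a)$]
\item Every Lipschitz Lie quasi-state on $M$ is the sum of a bounded linear functional and an invariant Lipschitz Lie quasi-state.
\item Every symplectic quasi-state on $M$ has the form
$$\zeta=t\mu+(1-t)\zeta_0,$$
where $0\leq t\leq1$, $\mu$ is a probability measure on $\widehat M$, and $\zeta_0$ is an invariant symplectic quasi-state.
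\end{enumerate}
\end{theorem}

\begin{proof}
$(a)$ By Theorem~\ref{t defect}, the group $\Ham(M)$ preserves the affine space $\zeta+\cA^*$. It acts on it by affine isometries, and the orbit of $\zeta$ is bounded. By a theorem of Bader, Gelander and Monod \cite[Theorem A]{BGM}, a group of isometries of an $L^1$-space which preserves a non-empty bounded set has a fixed point. As $\cA^*$ is an $L^1$-space, $\zeta+\cA^*$ contains an invariant element.

$(b)$ We subtract the largest possible measure, in the spirit of the decomposition of quasi-measures in \cite{GL}. Extend $\zeta$ to $C(\widehat M)$ by continuity, and put
$$\mathcal K(\zeta)=\{\nu\in\cA^*:\zeta-\nu\ \hbox{ is monotone}\}.$$
This set is weak$^*$-closed and contains $0$, and its elements satisfy $\nu(\unit)\leq1$. If $\nu_1,\nu_2\in\mathcal K(\zeta)$ and $G=G_1+G_2$ with $G_1,G_2\geq0$, then
$$\zeta(F+G)-\zeta(F)\geq\nu_1(G_1)+\nu_2(G_2).$$
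Taking the supremum over all such decompositions gives $\nu_1\vee\nu_2\in\mathcal K(\zeta)$. So the positive elements of $\mathcal K(\zeta)$ form a bounded increasing net, whose limit $\nu_\zeta\geq0$ is the greatest element of $\mathcal K(\zeta)$.

Let $\zeta'(F)=\zeta(F\circ\phi)$, with $\phi\in\Ham(M)$. By construction $\nu_{\zeta'}(F)=\nu_\zeta(F\circ\phi)$. On the other hand, $\lambda=\zeta'-\zeta$ is linear by Theorem~\ref{t defect}. Hence $\mathcal K(\zeta')=\mathcal K(\zeta)+\lambda$, and $\zeta'-\nu_{\zeta'}=\zeta-\nu_\zeta$. Thus the monotone Lie quasi-state $\zeta-\nu_\zeta$ is invariant. Put $t=\nu_\zeta(\unit)$ and normalise the two summands. A summand which vanishes at $\unit$ is zero by monotonicity, and is omitted.
\end{proof}

When there is enough room, the invariant summand is trivial, and we recover the exact conclusion of Gleason's theorem.

\begin{theorem}\label{t Gleason}
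Let $M$ be $\R^{2n}$ with $n\geq2$ or, more generally, a connected symplectic manifold of dimension at least four in which every compact set is displaceable. Then every Lipschitz Lie quasi-state on $M$ is linear. In particular, every symplectic quasi-state on $M$ is integration against a probability measure on $\widehat M$.
\end{theorem}

\begin{proof}
By Theorem~\ref{t main}$(a)$ we may assume that $\zeta$ is invariant. Given $F\in C_c^\infty(M)$, choose $\phi\in\Ham(M)$ displacing its support. Then $F'=F+F\circ\phi$ has compact support, $\|F'\|=\|F\|$, and $\zeta(F')=2\zeta(F)$. Iterating, and using the boundedness of $\zeta$, we get $\zeta(F)=0$. Hence $\zeta(F+c\unit)=c\,\zeta(\unit)$, which is linear.
\end{proof}

The theorem covers every product $N\times\R^2$, where $N$ is a connected symplectic manifold of positive dimension. It also covers Lipschitz Lie quasi-states defined only on $C_c^\infty(M)$, since these extend to $\cA$ by $\zeta(F+c\unit)=\zeta(F)$.\smallskip

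We turn to closed manifolds. A symplectic quasi-state is \emph{simple} if $\zeta(F^2)=\zeta(F)^2$ for all $F$. A compact set $Z$ is \emph{superheavy} if $\zeta(F)=0$ whenever $F$ vanishes on $Z$. The following properties, familiar from Floer theory, turn out to be consequences of the axioms.

\begin{corollary}\label{c closed}
Let $\zeta$ be a symplectic quasi-state on a closed connected symplectic manifold $M$ of dimension at least four.
\begin{enumerate}[$(a)$]
\item If $\zeta$ is not linear, no superheavy set is displaceable.
\item If $\zeta$ is simple and is not a Dirac measure, then it is invariant, and it vanishes on all functions with displaceable support.
\item If $M=M_1\times M_2$ is a symplectic product and the marginal $\zeta|_{C^\infty(M_1)}$ is simple, then this marginal is a Dirac measure or is invariant under $\Ham(M_1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $\zeta=t\mu+(1-t)\zeta_0$ as in Theorem~\ref{t main}.

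$(a)$ Here $t<1$. Suppose that $Z$ is superheavy and $\phi(Z)\cap Z=\emptyset$. Then $\zeta_0$ annihilates the non-negative functions vanishing on $Z$ and, by invariance, those vanishing on $\phi(Z)$. Take $0\leq F\leq1$ with $F=0$ on $Z$ and $F=1$ on $\phi(Z)$. We get $1=\zeta_0(F)+\zeta_0(\unit-F)=0$, a contradiction.

$(b)$ Suppose that $t>0$. For every $F$ we have $\zeta((F-\zeta(F))^2)=0$, so $F=\zeta(F)$ on the support of $\mu$, and $\zeta$ is a Dirac measure. Thus $t=0$. If $F$ and $F'=F\circ\phi$ have disjoint supports, then $(F+F')^2=(F-F')^2$, whence $4\zeta(F)^2=0$.

$(c)$ If $t>0$, the argument in $(b)$, applied to functions on $M_1$, shows that the marginal is a Dirac measure. If $t=0$, it is invariant.
\end{proof}

We finish with dimension two, which plays the part of the type $I_2$ summand. Let $\zeta$ be the Aarnes quasi-state on $S^2$ associated with three distinct points (see \cite{Aarnes} and \cite[\S1]{DZ}). It is simple, and every arc through two of the points is superheavy. So it is not a Dirac measure, and hence not linear. Since arcs are displaceable, it is not invariant either. By Corollary~\ref{c closed}$(c)$, it cannot be even one of the marginals of a symplectic quasi-state on $S^2\times S^2$, which strengthens the result of Polterovich quoted in the introduction.

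On $S^2$ itself, however, $\zeta$ is symplectic \cite[Theorem 8.1]{EP06}, so Corollary~\ref{c closed}$(b)$ fails there. Its derivation from Theorem~\ref{t defect} made no use of the dimension, and therefore Theorems~\ref{t defect} and~\ref{t main} fail too. Finally, Poisson commutativity on a surface does not depend on the area form. Identifying $\R^2$ smoothly with the complement of a point in $S^2$, we can restrict $\zeta$ to the dense subalgebra $C_c^\infty(\R^2)+\R\unit$. The result is a non-linear symplectic quasi-state on $\R^2$. The hypothesis $n\geq2$ in Theorem~\ref{t Gleason} is thus necessary.

\end{document}
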